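\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,times,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\p}{\partial}

\begin{document}

\title{Triangulation of Alexandrov spaces through stable covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite-dimensional Alexandrov space with curvature bounded below is homeomorphic to a locally finite simplicial complex. For a compact space, all extremal subsets can be made subcomplexes. The proof uses weighted Voronoi covers and resembles the \emph{stabilization} procedure of equivariant Morse theory. It follows that a compact Alexandrov space with an isometric action of a compact Lie group $G$ is a finite $G$-CW complex, and that a closed topological $4$-manifold has an Alexandrov metric exactly when it is smoothable.
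\end{abstract}

\maketitle

\section{Introduction}

The topology of Alexandrov spaces has been studied since the work of Burago-Gromov-Perelman \cite{BGP} and Perelman's Morse theory for distance functions \cite{Per}; see \cite{KLP} for a recent account. Perelman proved that every point has a conical neighborhood, and that the space is stratified by topological manifolds. Perelman-Petrunin \cite{PP} refined this stratification using extremal subsets, and Fujioka \cite{Fuj} showed that the refinement is locally cone-like in the sense of Siebenmann. Mitsuishi-Yamaguchi \cite{MY} constructed good coverings, whose nerves recover the homotopy type.

These results leave open whether an Alexandrov space is \emph{homeomorphic} to a simplicial complex. In dimensions at most $3$ this follows from the local structure and the triangulability of manifolds. We know of no earlier answer in any dimension $n\geq4$, even for Alexandrov spaces that are topological manifolds. There are three obstacles.

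\begin{enumerate}
\item[(C1)] Local topological information is not enough. There are non-triangulable closed manifolds in every dimension $n\geq4$ \cite{Fre,Man}.
\item[(C2)] Small balls are cones, but their boundary spheres have to be put in general position. Distance functions on a singular space are too rough for Sard's theorem.
\item[(C3)] Perelman's fibration theorem concerns semiconcave functions whose gradients make obtuse angles. The functions that cut a space into cells usually have neither property.
\end{enumerate}

Our approach resembles the stabilization of invariant Morse-Bott functions by Bao-Huq-Ning \cite{BHN}, which builds on Mayer \cite{May} and Bao-Lawson \cite{BL}. They repair a bad critical orbit by turning it into a local minimum. The remaining difficulty then sits on the rim of the resulting dimple, which is treated by induction on dimension. Each critical orbit on the rim comes back with its index raised by one; in terms of cells, one takes a cone. The outcome is \emph{stable}, meaning that descending manifolds stay inside their strata. Stability is also what makes transversality attainable, since it takes care of the directions normal to the strata.

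An Alexandrov space has no Morse function to start from, so no theorem of \cite{BHN} applies to it. We cover the space by analogues of dimples, namely the cells of a weighted Voronoi diagram, each of which is a cone over its rim. The rims form a stratified set of codimension one. A second, much finer diagram decomposes this set into cones, and so on. After $n+1$ stages nothing is left.

\medskip
\noindent\textbf{Guiding principle.}
\emph{A new cell may meet an old stratum only if its center lies in the closure of that stratum.} This stability requirement forces the new rims to be almost orthogonal to the old ones. General position is then needed only within a single stage. There it can be arranged by an explicit computation with the weights, with constants depending only on the dimension. This deals with (C2). For (C3), we show that the resulting maps reduce to maps of Perelman's type on the product of the space with a Euclidean space.

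\subsection{Main results}
By an \emph{Alexandrov space} we mean a complete length space of finite Hausdorff dimension with curvature at least $\kappa$, for some $\kappa\in\R$. It may have boundary. We write $|xy|$ for the distance between points, and $d_A$ for the distance function from a point or a closed set $A$.

\begin{definition}[Extremal subsets \cite{PP}]
A closed subset $E$ of an Alexandrov space $X$ is \emph{extremal} if, whenever $q\in X$ and $d_q|_E$ has a local minimum at $p\neq q$, the function $d_q$ has no positive directional derivative at $p$.
\end{definition}

It suffices to test points $q\notin E$, as one sees by sliding $q$ towards $p$. The boundary of $X$ is extremal, and a compact Alexandrov space has only finitely many extremal subsets \cite{PP}.

\begin{theorem}\label{thm:main}
Let $X$ be an Alexandrov space and let $\cE$ be a locally finite family of extremal subsets. Then $X$ is homeomorphic to a locally finite simplicial complex in which every member of $\cE$ is a subcomplex. In particular, a compact Alexandrov space has a finite triangulation in which all extremal subsets are subcomplexes.
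\end{theorem}

The homeomorphism is topological; we do not claim that it is Lipschitz. The theorem applies, for instance, to all Gromov-Hausdorff limits of Riemannian $n$-manifolds with a common lower bound on sectional curvature, collapsed or not.

The first corollary gives Alexandrov spaces the kind of cells that stable functions provide on smooth $G$-manifolds.

\begin{corollary}\label{cor:equivariant}
If a compact Lie group $G$ acts isometrically on a compact Alexandrov space $X$, then $X$ has the structure of a finite $G$-CW complex.
\end{corollary}

\begin{corollary}\label{cor:manifolds}
A closed connected topological $4$-manifold is homeomorphic to an Alexandrov space if and only if it is smoothable. For every $n\geq4$, some closed connected topological $n$-manifold is not homeomorphic to any Alexandrov space.
\end{corollary}

We now formulate the notion of stability behind these results. A \emph{centered cover} of $X$ is a locally finite cover $\cV=\{V_a\}$ by compact sets, called \emph{cells}, together with a \emph{center} $x_a\in V_a$ for each $a$ that lies in no other cell. The \emph{wall} of $\cV$ and the \emph{rim} of $V_a$ are
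\[
W(\cV)=\bigcup_{a\neq b}V_a\cap V_b,\qquad \p V_a=V_a\cap W(\cV).
\]

\begin{definition}[Stable]\label{def:stable}
Let $\cC$ be a locally finite family of closed subsets of $X$. A centered cover is \emph{stable} relative to $\cC$ if for each cell there is a homeomorphism
\[
h_a:\p V_a\times[0,\infty)\longrightarrow V_a\setminus\{x_a\}
\]
such that $h_a(y,0)=y$ and $h_a^{-1}(C)=(C\cap\p V_a)\times[0,\infty)$ for all $C\in\cC$.
\end{definition}

By compactness, $h_a$ identifies $V_a$ with the closed cone over its rim, with apex $x_a$. Here the cone over the empty set is a point. The curves $h_a(y,\cdot)$ play the role of flow lines. They respect every member of $\cC$, so a member that meets $V_a$ must contain $x_a$.

\begin{theorem}\label{thm:stabilization}
Let $X$ and $\cE$ be as in Theorem \ref{thm:main}, and let $n=\dim X$. There are centered covers $\cV^1,\dots,\cV^{n+1}$ such that
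\begin{enumerate}
\item $\cV^s$ is stable relative to $\cC_{s-1}:=\cE\cup\cV^1\cup\dots\cup\cV^{s-1}$ for each $s$;
\item $W(\cV^1)\cap\dots\cap W(\cV^{n+1})=\emptyset$.
\end{enumerate}
\end{theorem}

Section \ref{sec:stab} deduces Theorem \ref{thm:main} and its corollaries from Theorem \ref{thm:stabilization}. In Section \ref{sec:generic} we construct Voronoi covers in uniform general position. Section \ref{sec:stable} extends the fibration theorem and uses it to prove Theorem \ref{thm:stabilization}. Section \ref{sec:examples} contains two examples.

\section{Stabilization}\label{sec:stab}

In this section we assume Theorem \ref{thm:stabilization}. The induction below corresponds to the one in \cite[Section 2]{BHN}: a center contributes a vertex, and a simplex on the rim contributes a simplex of one higher dimension. Triangulating by iterated cones is classical, and the substance of the proof lies in the existence of the covers.

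\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $X_0=X$ and $X_s=W(\cV^1)\cap\dots\cap W(\cV^s)$. We prove by descending induction on $s$ that $X_s$ has a locally finite triangulation in which $C\cap X_s$ is a subcomplex for every $C\in\cC_s$. For $s=n+1$ the set $X_s$ is empty, and the case $s=0$ is the theorem.

Suppose that $X_s$ has been triangulated in this way, and let $V_a\in\cV^s$. Then
\[
P_a:=V_a\cap X_s=\p V_a\cap X_{s-1}
\]
is a finite subcomplex. Whether a point lies in $X_{s-1}$ depends only on which members of $\cC_{s-1}$ contain it. Hence $h_a^{-1}(X_{s-1})=P_a\times[0,\infty)$. Since $X_{s-1}$ is closed, there are two possibilities. If $x_a\notin X_{s-1}$, then $V_a\cap X_{s-1}$ is empty. If $x_a\in X_{s-1}$, then $h_a$ identifies $V_a\cap X_{s-1}$ with the cone over $P_a$.

Distinct cells meet only along their rims, and the cover is locally finite. Therefore $X_{s-1}$ is homeomorphic to the locally finite complex obtained from $X_s$ by attaching the simplicial cone $x_a*P_a$ for each center $x_a\in X_{s-1}$. For $C\in\cC_{s-1}$, the set $C\cap X_{s-1}$ is the union of $C\cap X_s$ and the cones $x_a*(C\cap P_a)$ with $x_a\in C\cap X_{s-1}$. This is a subcomplex.
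\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equivariant}]
The quotient $X/G$ is a compact Alexandrov space \cite{BGP}. For each closed subgroup $H$, the image of the fixed set $X^H$ in $X/G$ is extremal \cite[Section 4]{PP}. Triangulate $X/G$ so that all these images are subcomplexes. Given two points over the same open simplex, the stabilizer of each is conjugate into that of the other. So the orbit type is constant over each open simplex. By Illman \cite[Sections 5 and 6]{Ill}, a triangulation of the orbit space with this property lifts, after barycentric subdivision, to a $G$-CW structure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:manifolds}]
A closed Riemannian manifold is an Alexandrov space. Conversely, in a triangulated topological $4$-manifold the vertex links are simply connected closed $3$-manifolds. They are spheres by the Poincar\'e conjecture, proved by Perelman. The manifold is thus PL, and PL $4$-manifolds are smoothable. For the last assertion, take Freedman's non-smoothable $E_8$-manifold \cite{Fre} when $n=4$, and Manolescu's non-triangulable manifolds \cite{Man} when $n\geq5$.
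\end{proof}

\section{Genericity of transverse Voronoi covers}\label{sec:generic}

From now on $X$ has dimension $n\geq1$ and, after rescaling, curvature at least $-1$. We write $\angle xyz$ for the angle between shortest paths from $y$ to $x$ and to $z$, and $\tilde\angle xyz$ for the \emph{Euclidean} comparison angle. We use the following standard facts \cite{BGP,OS}.
\begin{itemize}
\item $X$ is proper and has topological dimension $n$.
\item Angles are at least the hyperbolic comparison angles, and are lower semicontinuous under convergence of shortest paths.
\item The pairwise angles of three directions at a point add up to at most $2\pi$.
\item The rescalings of $X$ at a point converge to the tangent cone, which is a metric cone. On a dense set of points it is isometric to $\R^n$.
\item The size of an $\varepsilon$-separated set of directions at a point is bounded in terms of $n$ and $\varepsilon$. So is the size of an $\varepsilon r$-separated subset of a ball of radius $r\leq2$.
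\end{itemize}

A small number $\delta>0$ will be fixed at the end, depending only on $n$. Unless stated otherwise, the constants in $O(\cdot)$ depend only on $n$.

\subsection{Strained distance functions}
This subsection collects variants of the strainer estimates of \cite[Section 5]{BGP}.

\begin{definition}[Strained]
A closed set $A$ is \emph{strained} at $y\notin A$ if there is an \emph{opposite point} $z\neq y$ such that every shortest path from $y$ to $A$ makes an angle greater than $\pi-\delta$ with every shortest path from $y$ to $z$.
\end{definition}

If $\alpha$ and $\zeta$ are the directions of two such paths, then every direction $\xi$ at $y$ satisfies
\begin{equation}\label{eq:opposite}
|\angle(\alpha,\xi)+\angle(\zeta,\xi)-\pi|<\delta .
\end{equation}
In particular, a different choice of $\alpha$ changes $\angle(\alpha,\xi)$ by at most $2\delta$. The estimates below thus hold for all choices of shortest paths.

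\begin{lemma}\label{lem:strained}
Let the points $x_1,\dots,x_N$ be strained at $y$. For all $y'\neq y$ close enough to $y$, they are strained at $y'$, and
\begin{enumerate}
\item $\angle x_ay'x_b=\angle x_ayx_b+O(\delta)$;
\item $\cos\angle x_ay'y=(|x_ay'|-|x_ay|)/|yy'|+O(\delta)$.
\end{enumerate}
Moreover, there are unit vectors $e_a\in\R^n$ with $e_a\cdot e_b=\cos\angle x_ayx_b+O(\delta)$.
\end{lemma}

\begin{proof}
Let $z_a$ be opposite to $x_a$ at $y$. By semicontinuity it is still opposite at $y'$, and
\[
\angle x_ay'x_b\geq\angle x_ayx_b-O(\delta),\qquad \angle z_ay'x_b\geq\angle z_ayx_b-O(\delta).
\]
Together with \eqref{eq:opposite} at $y$ and $y'$, this gives (1).

Consider the thin triangles $x_ayy'$ and $z_ayy'$. As $y'\to y$, their four hyperbolic comparison angles at $y$ and $y'$ add up to $2\pi-o(1)$. By \eqref{eq:opposite}, the four actual angles add up to at most $2\pi+2\delta$. So each angle is within $2\delta+o(1)$ of its comparison angle, and (2) follows from the law of cosines.

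For the last assertion, apply (1) at a point $y'$ with tangent cone $\R^n$.
\end{proof}

\begin{lemma}\label{lem:conical}
For each $x\in X$ there is $\rho(x)>0$ with the following property. If $0<|xy|\leq\rho(x)$, then $x$ is strained at $y$, and
\[
|\angle xyw-\tilde\angle xyw|\leq\delta\qquad\text{whenever } 0<|yw|\leq10|xy|.
\]
\end{lemma}

\begin{proof}
Let $y_j\to x$ and $0<|y_jw_j|\leq10|xy_j|$. It suffices to verify both assertions along a subsequence. Rescale by $|xy_j|^{-1}$, and assume that $y_j\to y$ and $w_j\to w$ in the tangent cone at $x$, whose vertex we call $o$. Choose $z_j\to2y$. Then $\tilde\angle xy_jz_j\to\pi$. So $x$ is strained at $y_j$ for large $j$, and
\[
\angle xy_jw_j+\angle z_jy_jw_j\leq\pi+o(1).
\]

Suppose $w\neq y$. In a cone, the squared distance from $w$ to $ty$ is $t^2$ plus an affine function of $t\geq0$. Hence $\tilde\angle oyw+\tilde\angle(2y)yw=\pi$. Each of the two angles displayed above is at least its comparison angle up to $o(1)$, so each differs from it by $o(1)$.

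If $w=y$, then also $\tilde\angle xw_jz_j\to\pi$. The argument with four angles from the previous proof applies to the triangles $xy_jw_j$ and $z_jy_jw_j$, now with error $o(1)$.
\end{proof}

Suppose $x_1,\dots,x_N$ are strained at $y$, and write $d_a=d_{x_a}$. Choose a shortest path from $y$ to each $x_a$. For functions presented as $f=\Phi(d_1,\dots,d_N)$ and $g=\Psi(d_1,\dots,d_N)$, with $\Phi$ and $\Psi$ smooth, put
\begin{equation}\label{eq:pairing}
\langle f,g\rangle_y=\sum_{a,b}\p_a\Phi\,\p_b\Psi\,\cos\angle x_ayx_b ,
\end{equation}
where the derivatives are taken at $(d_1(y),\dots,d_N(y))$. This pairing stands in for the inner product of gradients. When $N$ and the derivatives are bounded, Lemma \ref{lem:strained} shows that it is within $O(\delta)$ of the inner product of the vectors $\sum\p_a\Phi\,e_a$ and $\sum\p_b\Psi\,e_b$ in $\R^n$.

\subsection{Weighted Voronoi covers}

\begin{construction}
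A \emph{site} is a triple $(x_a,R_a,t_a)$ with
\[
x_a\in X,\qquad 0<R_a\leq\min\{\rho(x_a)/2,\,1/100\},\qquad 0\leq t_a\leq1/100 .
\]
We call $t_a$ its \emph{weight}, and put
\[
r_a=\sqrt{1+2t_a}\,R_a\in[R_a,1.01R_a],\qquad \psi_a=\frac{d_a^2-r_a^2}{2R_a}.
\]
A finite or infinite sequence of sites is \emph{ordered} if $R_b\geq R_a$ and $|x_ax_b|\geq r_b$ whenever $b<a$. A set $J$ of at least two indices is \emph{tied} at $y$ if the numbers $\psi_a(y)$, $a\in J$, are equal and nonpositive. Finally, let
\[
c_{ab}(y)=\frac{d_a(y)^2+d_b(y)^2-|x_ax_b|^2}{2R_aR_b},\qquad Q_y(\lambda)=\sum_{a,b\in J}\lambda_a\lambda_bc_{ab}(y)\quad(\lambda\in\R^J).
\]
\end{construction}

\begin{lemma}\label{lem:pair}
If two sites $a,b$ of an ordered sequence are tied at $y$, then
\begin{equation}\label{eq:pair}
R_j/5<d_j(y)<2R_j\quad\text{and}\quad c_{jj}(y)-c_{ab}(y)>0.4\qquad\text{for } j=a,b.
\end{equation}
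At any point $y$ satisfying \eqref{eq:pair}, both $x_a$ and $x_b$ are strained, and $\langle\psi_a,\psi_b\rangle_y=c_{ab}(y)+O(\delta)$.
\end{lemma}

\begin{proof}
Say $b<a$, and let $v\leq0$ be the common value, so that $d_j^2=r_j^2+2R_jv$. From $|x_ax_b|\geq r_b$ we get
\[
c_{ab}\leq\frac{r_a^2}{2R_aR_b}+\frac v{R_a}+\frac v{R_b},\qquad\text{while}\qquad c_{jj}=\frac{r_j^2}{R_j^2}+\frac{2v}{R_j}.
\]
Since $v\leq0$ and $R_b\geq R_a$, we have $c_{bb}-c_{ab}\geq1-0.51$. Since $v\geq-r_a^2/(2R_a)$, we have $c_{aa}-c_{ab}\geq r_a^2/(2R_a^2)\geq1/2$. Both ratios $d_j/R_j$ are at most $1.01$, and $|c_{ab}|\leq d_ad_b/(R_aR_b)$ by the triangle inequality. Thus $0.49\leq c_{jj}-c_{ab}\leq2.02\,d_j/R_j$, which proves \eqref{eq:pair}.

Under \eqref{eq:pair} we have $0<d_j\leq\rho(x_j)$ and $d_a\leq10d_b$. Lemma \ref{lem:conical}, with $x=x_b$ and $w=x_a$ for the angle, gives the remaining assertions.
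\end{proof}

Consequently, if $J$ is tied at $y$, there are vectors $v_a\in\R^n$, $a\in J$, with
\begin{equation}\label{eq:vectors}
|v_a|\leq1.01,\qquad v_a\cdot v_b=c_{ab}(y)+O(\delta).
\end{equation}

The next proposition is our transversality theorem. It is essential that $\eta$ does not depend on $\delta$ or on the function $R$.

\begin{proposition}\label{prop:generic}
There is $\eta=\eta(n)>0$ such that the following holds when $\delta$ is small in terms of $n$. For any function $R:X\to(0,\infty)$, there is an ordered sequence of sites with $R_a\leq R(x_a)$ such that
\begin{enumerate}
\item the open balls $B(x_a,r_a)$ form a locally finite cover of $X$;
\item if $J$ is tied at $y$, then $|J|\leq n+1$, and $Q_y(\lambda)\geq\eta|\lambda|^2$ for all $\lambda\in\R^J$ with $\sum\lambda_a=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose the sites one at a time. Step 1 selects $x_a$ and $R_a$, and works for any choice of weights. Steps 2 and 3 show how to select $t_a$ before passing to the next site.

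\medskip
\noindent\textbf{Step 1}

Decrease $R$ so that its values are powers of $2$ and $R(x)\leq\min\{\rho(x)/2,1/100\}$. Let $D_j$ be the closed ball of radius $j$ about a base point. In round $j$ we cover $D_j$. At the start of the round, replace $R$ by its minimum with the last $R_a$ chosen, if there is one. While $D_j$ is not covered by the balls chosen so far, let $x_a$ be an uncovered point of $D_j$ at which $R$ is largest, and put $R_a=R(x_a)$. The resulting sequence is ordered.

Each round ends. Otherwise $R_a\to0$, because the centers lie in a compact set and $|x_ax_b|\geq R_b$ for $b<a$. The uncovered parts of $D_j$ are nested nonempty compact sets, so they have a common point $x$. Then $R_a\geq R(x)$ throughout the round, a contradiction. The centers chosen after round $j$ lie outside $D_j$, so (1) holds.

\medskip
\noindent\textbf{Step 2}

Call $b<a$ a \emph{neighbor} of $a$ if $|x_ax_b|\leq r_b+2R_a$. This does not involve $t_a$. Any earlier site that is tied with $a$ somewhere is a neighbor.

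\begin{claim}
A site has at most $N_0=N_0(n)$ neighbors.
\end{claim}

\begin{proof}[Proof of Claim]
The centers of the neighbors with $R_b\leq100R_a$ are $R_a$-separated and lie within $103R_a$ of $x_a$. So their number is bounded.

Let $b<b'$ be two of the other neighbors, and put $D=|x_ax_b|$ and $D'=|x_ax_{b'}|$. Then $100R_a\leq D'\leq1.03R_{b'}\leq1.03D$, and
\[
D^2-|x_bx_{b'}|^2\leq D^2-r_b^2\leq4R_aD .
\]
Hence $\cos\tilde\angle x_bx_ax_{b'}\leq2R_a/D'+D'/(2D)<0.54$. The triangle has sides shorter than $0.03$, so $\angle x_bx_ax_{b'}\geq1/2$. This bounds the number of these neighbors too.
\end{proof}

\noindent\textbf{Step 3}

Put $\omega=2^{-N_0}/1000$. Choose $1=\eta_0\gg\eta_1\gg\dots\gg\eta_{n+1}>0$, with each $\eta_k$ small in terms of $n$ and $\eta_{k-1}$ as required below, and assume $\delta\ll\eta_{n+1}^2$. We maintain the following property for the sites chosen so far:
\begin{equation}\label{eq:induction}
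Q_y(\lambda)\geq\eta_k^2|\lambda|^2\quad\text{if $J$ is tied at $y$, }\ |J|=k+1\leq n+2,\ \text{ and }\sum\lambda_j=0 .
\end{equation}

Suppose $x_a$ and $R_a$ have just been chosen. Let $J$ consist of $a$ and $k$ of its neighbors, where $1\leq k\leq n+1$. Call $t\in[0,1/100]$ \emph{bad} for $J$ if \eqref{eq:induction} fails for $J$ when $t_a=t$.

\begin{claim}
There are no bad values $t^-<t<t^+$ for $J$ with both gaps at least $\omega$.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose there are. For the middle value $t$, choose a point $y$ where $J$ is tied and a unit vector $\lambda$ with $\sum\lambda_j=0$ and $Q_y(\lambda)<\eta_k^2$. With the vectors \eqref{eq:vectors} at $y$, we have $|\sum\lambda_jv_j|=O(\eta_k)$.

We first check that $|\lambda_a|\geq\eta_{k-1}/10$. If $k=1$, then $|\lambda_a|=1/\sqrt2$. If $k\geq2$ and the inequality fails, delete the entry $\lambda_a$ and add it to another entry. The resulting $\lambda'\in\R^{J\setminus\{a\}}$ has sum zero and length at least $0.8$, while $|\sum\lambda'_jv_j|\leq0.21\eta_{k-1}+O(\eta_k)$. This contradicts \eqref{eq:induction} for $J\setminus\{a\}$.

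Keep $\lambda$ fixed, and for $z\in X$ put
\[
F(z)=\frac1{R_a}\sum_{j\in J}\frac{\lambda_jd_j(z)^2}{2R_j},\qquad \beta=\sum_{j\in J}\frac{\lambda_jR_a}{R_j},\qquad P(z)=\sum_{j\in J}\lambda_jc_{ja}(z).
\]
Expanding the definitions gives the exact identities
\begin{equation}\label{eq:identities}
Q_z(\lambda)=2\beta F(z)+\mathrm{const},\qquad P(z)=F(z)-F(x_a)+\beta\,\frac{d_a(z)^2}{2R_a^2},
\end{equation}
where the constant does not depend on $z$.

Choose $t'\in\{t^-,t^+\}$ so that $\Delta:=\lambda_a(t'-t)$ satisfies $\beta\Delta\leq0$. Let $y'$ be a point where $J$ is tied when $t_a=t'$. Since $d_j^2/(2R_j)=\psi_j+(\frac12+t_j)R_j$ and $\sum\lambda_j=0$, we have $F(y')-F(y)=\Delta$. The first identity in \eqref{eq:identities} gives
\[
Q_{y'}(\lambda)+2|\beta\Delta|=Q_y(\lambda)<\eta_k^2 .
\]
By \eqref{eq:vectors} at $y'$, we have $Q_{y'}(\lambda)\geq-O(\delta)$. Thus $|\beta\Delta|=O(\eta_k^2)$. Both $Q_y(\lambda)$ and $Q_{y'}(\lambda)$ are less than $\eta_k^2$, so \eqref{eq:vectors} and the Cauchy-Schwarz inequality show that $P(y)$ and $P(y')$ are $O(\eta_k)$. The second identity now gives
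\[
|\Delta|\leq O(\eta_k)+|\beta| .
\]
Multiplying by $|\Delta|\leq1$, we obtain $\Delta^2=O(\eta_k)$. But $|\Delta|\geq\omega\eta_{k-1}/10$, which is a contradiction when $\eta_k$ is small.
\end{proof}

The bad values for $J$ therefore lie in two intervals of length $2\omega$. There are at most $2^{N_0}$ sets $J$, and $4\omega\,2^{N_0}<1/100$. So some weight $t_a$ is bad for no $J$, and \eqref{eq:induction} persists.

Finally, suppose $n+2$ sites were tied at $y$. The corresponding vectors $v_j\in\R^n$ would satisfy $\sum\lambda_jv_j=0$ for some unit vector $\lambda$ with sum zero. Then $Q_y(\lambda)=O(\delta)$, contrary to \eqref{eq:induction}. This proves (2), with $\eta=\eta_{n+1}^2$.
\end{proof}

Given sites as in Proposition \ref{prop:generic}, define their \emph{Voronoi cover} by
\[
V_a=\{y\in X\mid\psi_a(y)\leq\psi_b(y)\text{ for all }b\}.
\]
Since $\min_b\psi_b<0$ everywhere, $V_a$ is a compact subset of $B(x_a,r_a)$, and the cells form a locally finite cover. We have $\psi_a(x_a)\leq-R_a/2$, whereas $\psi_b(x_a)\geq0$ for $b<a$ and $\psi_b(x_a)\geq-R_a/100$ for $b>a$. So this is a centered cover with centers $x_a$. At a point of the wall, the cells containing it are tied. Near any point $y$, the cells are determined by the inequalities among the functions $\psi_b$ with $y\in V_b$.

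\begin{remark}
Steps 1 and 2 are the usual proof of the Besicovitch covering theorem. Removing degenerate configurations by varying weights is the idea of sliver exudation \cite{CDEFT}. In our setting neighboring radii need not be comparable, and there are no coordinates. The normalization by $2R_a$ and the identities \eqref{eq:identities} deal with these two points.
\end{remark}

\section{Stability of Voronoi covers}\label{sec:stable}

\subsection{An isotopy lemma}
A \emph{marked space} is a locally compact metrizable space with a locally finite indexed family of closed subsets. Homeomorphisms of marked spaces are required to preserve each of these subsets. Subspaces and products inherit markings, and intervals and Euclidean spaces are unmarked unless we say otherwise.

A continuous map $p:Z\to B$ from a marked space is a \emph{submersion} at $z$ if some open neighborhood of $z$ is homeomorphic, as a marked space over $B$, to $F_0\times B_0$. Here $F_0$ is marked and $B_0\subseteq B$ is open. This property persists when $p$ is restricted over a subspace of $B$.

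For a compact marked space $L$, a \emph{marked cone} $cL$ is the open cone over $L$, with a marking that restricts to the product marking on $L\times(0,\infty)$.

\begin{definition}[Tame]
Only the empty space is \emph{tame of height at most $-1$}. A marked space is \emph{tame of height at most $m$} if each point is the apex of an open neighborhood $cL$, where $L$ is compact and tame of height at most $m-1$.
\end{definition}

This is a marked version of Perelman's MCS spaces. Such a space has dimension at most $m$. Open subsets of tame spaces are tame, and so is $\R^k$ marked by finitely many closed polyhedral cones. Products of tame spaces are tame, by induction on the sum of the heights. Indeed, $cL\times cL'$ is a cone over the join $L*L'$, which is covered by open copies of $cL\times L'$ and $L\times cL'$.

Recall that a \emph{CS set} is a metrizable space with a finite filtration by closed subsets $Z^{(j)}$, such that each stratum $Z^{(j)}\setminus Z^{(j-1)}$ is a $j$-manifold whose points have neighborhoods filtered homeomorphic to $\R^j\times cL$. Here $L$ is a compact filtered space, whose own strata need not be manifolds. We use the stratum-preserving form of Siebenmann's bundle theorem.

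\begin{theorem}[{\cite[Section 6, in particular 6.9, 6.10 and 6.14]{Sie}}]\label{thm:siebenmann}
Let $p:Z\to I$ be a proper map from a filtered metrizable space to an interval. Suppose that every point has a filtration-preserving product chart for $p$, and that every fiber is a CS set in the induced filtration. Then $p$ has a filtration-preserving trivialization.
\end{theorem}

\begin{lemma}\label{lem:isotopy}
Let $p:Z\to I$ be a proper submersion from a marked space to an interval, with tame fibers of bounded height. Then $Z$ is homeomorphic to $p^{-1}(t)\times I$ as a marked space over $I$, for any $t\in I$.
\end{lemma}

\begin{proof}
Let $F$ be tame. For $z\in F$, let $\ell(z)$ be the largest $l$ such that $z$ lies on the axis $\R^l\times\{\text{apex}\}$ of a marked neighborhood $\R^l\times cL$, with $L$ compact and tame. In such a neighborhood, $\ell=l$ along the axis. Off the axis, $\ell\geq l+1$ because $L$ is tame, and $\ell$ depends only on the coordinate in $L$. Hence the sets $\{\ell\leq j\}$ make $F$ a CS set. This filtration is preserved by homeomorphisms between marked open subsets. Membership in a marked subset is locally constant along each stratum.

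Filter $Z$ by applying this construction to every fiber. The product charts of $p$ preserve the filtration, so Theorem \ref{thm:siebenmann} gives a trivialization. Each of its paths $\{z\}\times I$ stays in one stratum of $Z$. The product charts show that membership in a marked subset is locally constant on that stratum. So the trivialization preserves the marking.
\end{proof}

\subsection{Regular maps}
We need the following case of Perelman's local fibration theorem, in its version relative to an extremal subset. For closed sets $A,A'$ not containing $y$, let $\theta_y(A,A')$ be the smallest angle between shortest paths from $y$ to $A$ and to $A'$.

\begin{theorem}[{\cite{Per,PP}; see \cite[Sections 6 and 9]{Kap}}]\label{thm:perelman}
Let $Y$ be an Alexandrov space marked by one extremal subset. Let $H_i=\sum_\alpha m_{i\alpha}d_{A_\alpha}$, $0\leq i\leq k$, be finite sums, where $m_{i\alpha}\geq0$ and the closed sets $A_\alpha$ do not contain $y$. Suppose that
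\begin{enumerate}
\item $\sum_{\alpha,\beta}m_{i\alpha}m_{j\beta}\cos\theta_y(A_\alpha,A_\beta)<0$ for all $i\neq j$;
\item in some direction at $y$, all the $H_i$ have positive derivative.
\end{enumerate}
Then $H:Y\to\R^{k+1}$ is a submersion at $y$.
\end{theorem}

It follows from the definition that finite unions and products of extremal subsets are extremal, and that the faces of a Euclidean orthant are extremal.

\begin{lemma}\label{lem:several}
Theorem \ref{thm:perelman} also holds when $Y$ is marked by a locally finite family of extremal subsets.
\end{lemma}

\begin{proof}
The statement is local, so let the family be $E_1,\dots,E_q$. We may enlarge it so that $E_1=E_2=Y$. Let $m=\dim Y$. Take an orthant $T$ with faces $T_1,\dots,T_q$ that use disjoint sets of coordinates, where $\dim T_i=i(m+1)$. Apply Theorem \ref{thm:perelman} at $(y,0)$ to the pullback of $H$ to $Y\times T$, with the extremal subset
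\[
\widehat E=\bigcup_iE_i\times T_i .
\]
The set $E_i\times T_i$ is the closure of the set of points where the local dimension of $\widehat E$ lies between $\dim T_i$ and $\dim T_i+m$. Local dimension is constant along the base directions of a product chart. So each $E_i\times T_i$ is a product in the chart. The same is then true of
\[
Y\times\{0\}=(E_1\times T_1)\cap(E_2\times T_2)
\]
and of its intersections $E_i\times\{0\}$ with the sets $E_i\times T_i$. Now restrict the chart to $Y\times\{0\}$.
\end{proof}

We next remove the sign conditions, at the price of requiring the distance functions to be strained. Mark $X$ by $\cE$.

\begin{definition}[$K$-regular]
Let $K\geq1$. A map $f=\Phi(d_1,\dots,d_N)$ to $\R^k$, with $\Phi$ smooth, is \emph{$K$-regular} at $y$ if the points $x_1,\dots,x_N$ are strained at $y$, and
\[
N\leq K,\qquad|\p_a\Phi_i|\leq K,\qquad\sum_{i,j}\lambda_i\lambda_j\langle f_i,f_j\rangle_y\geq|\lambda|^2/K\quad\text{for all }\lambda\in\R^k .
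\]
The derivatives are evaluated as in \eqref{eq:pairing}.
\end{definition}

\begin{proposition}\label{prop:regular}
Let $\delta$ be small in terms of $n$ and $K$, and let $f$ be a map to $\R^k$ that is $K$-regular at $y$. Then $k\leq n$, the map $f$ is a submersion at $y$, and near $y$ its fiber is tame of height at most $n-k$.
\end{proposition}

\begin{proof}
In this proof the constants in $O(\cdot)$ may depend on $K$. The pairings of any $n+1$ components of $f$ would be within $O(\delta)$ of a Gram matrix of vectors in $\R^n$. Such a matrix is singular, so $k\leq n$. We treat linear $\Phi$ first, then general $\Phi$, and then the fibers.

\medskip
\noindent\textbf{Step 1}

Suppose that each $f_i$ is a linear combination of distance functions. For use in Step 2, we work on any Alexandrov space $Y$ marked by extremal subsets, and allow distances from closed sets $A_1,\dots,A_N$ strained at $y$. The pairing and $K$-regularity are defined as before. Let $z_a$ be a point opposite to $A_a$.

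After a linear change of the target, we may assume that the matrix $\langle f_i,f_j\rangle_y$ is the identity. The coefficients remain $O(1)$. Let $w_0,\dots,w_k\in\R^k$ be the vertices of a regular simplex centered at $0$, scaled so that $w_i\cdot w_j=-1$ for $i\neq j$. Near $(y,0)\in Y\times\R$, define
\[
H_i(z,t)=w_i\cdot f(z)+M\sum_a\bigl(d_{A_a}(z)+d_{z_a}(z)\bigr)+\frac{1+t}2 .
\]
For a suitable $M=O(1)$, each $H_i$ is a nonnegative combination of the distances from the sets $A_a\times\R$, $\{z_a\}\times\R$ and $Y\times\{-1\}$.

By \eqref{eq:opposite}, the pairing of $d_{A_a}+d_{z_a}$ with each of these distance functions is $O(\delta)$. So the sum in condition (1) of Theorem \ref{thm:perelman} equals $-1+\frac14+O(\delta)$, which is negative. Condition (2) holds in the direction of increasing $t$. By Lemma \ref{lem:several}, $H$ is a submersion at $(y,0)$.

Let $t'$ be the average of $H_0,\dots,H_k$. Then $(z,t)\mapsto(z,t')$ is a local homeomorphism of marked spaces, and $H_i=w_i\cdot f(z)+t'$. Up to a linear isomorphism of $\R^{k+1}$, the map $H$ has become $f\times\mathrm{id}_\R$. Restricting to one value of $t'$ shows that $f$ is a submersion at $y$.

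\medskip
\noindent\textbf{Step 2}

For general $\Phi$, write $d=(d_1,\dots,d_N)$, and let $\Lambda$ be the Jacobian matrix of $\Phi$ at $d(y)$. Consider $Y=X\times\R^N\times\R^k$ near the point $(y,d(y),f(y))$, with Euclidean coordinates $(s,t)$. Let $\sigma_i(s,t)$ be the signed distance from the hypersurface $\{t_i=\Phi_i(s)\}$. Multiply it by a constant so that its gradient at the base point is that of $t_i-\Phi_i(s)$.

Up to an additive constant, the signed distance from a smooth hypersurface is locally the distance from a compact piece of a nearby parallel hypersurface, and that piece is strained. The same applies to the coordinates $s_a$ and $t_i$. So, up to additive constants, the components of
\[
\widehat f=(d-s,\ \sigma,\ t)
\]
are linear combinations of strained distance functions on $Y$. The combination of these components with coefficients $(\mu,\nu,\xi)$ has self-pairing
\[
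\Bigl|\sum_a\mu_ae_a\Bigr|^2+|\mu+\Lambda^T\nu|^2+|\nu+\xi|^2+O(\delta)|\mu|^2 ,
\]
where the $e_a$ come from Lemma \ref{lem:strained}. Regularity of $f$ gives $|\sum_a(\Lambda^T\nu)_ae_a|^2\geq|\nu|^2/(2K)$. The three squares therefore control first $\nu$, and then $\mu$ and $\xi$. Thus $\widehat f$ is $K'$-regular for some $K'=K'(n,K)$, and it is a submersion by Step 1.

The set $\{d-s=0,\ \sigma=0\}$ is the graph of $(d,f)$ over a neighborhood of $y$, and $t=f$ on it. Restricting $\widehat f$ over $\{0\}\times\{0\}\times\R^k$ shows that $f$ is a submersion at $y$.

\medskip
\noindent\textbf{Step 3}

We prove tameness by descending induction on $k$, for all $K$ at once, as in \cite{Per}. The case $k=n+1$ is vacuous. Let $F$ be the fiber through $y$, and let $p\in F$ be near $y$. By Lemma \ref{lem:strained}, $f$ is $2K$-regular at $p$. If $q\in F\setminus\{p\}$ is close enough to $p$, then $p$ is strained at $q$ by Lemma \ref{lem:conical}. Moreover, Lemma \ref{lem:strained}(2) gives
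\[
\langle f_i,d_p\rangle_q=\frac{f_i(q)-f_i(p)}{|pq|}+O(\delta)=O(\delta).
\]
Hence $(f,d_p)$ is $4K$-regular at $q$.

For small $r$, Step 2 and the induction hypothesis now show that
\[
d_p:F\cap\{0<d_p<r\}\longrightarrow(0,r)
\]
is a proper submersion whose fibers are tame of height at most $n-k-1$. By Lemma \ref{lem:isotopy}, $F\cap\{d_p<r\}$ is a marked cone over such a fiber, with apex $p$.
\end{proof}

\subsection{The cone structure of the cells}

\begin{construction}\label{con:covers}
Suppose that $\cV^1,\dots,\cV^{s-1}$ have been constructed. For each $x\in X$, choose $R(x)>0$ so small that
\begin{itemize}
\item every member of $\cC_{s-1}$ that meets the closed ball $\overline B(x,2R(x))$ contains $x$;
\item $R(x)\leq\delta R_b$ for every earlier cell $V_b$ containing $x$.
\end{itemize}
This is possible because $\cC_{s-1}$ is a locally finite family of closed sets. Let $\cV^s$ be the Voronoi cover given by Proposition \ref{prop:generic} for this function $R$. We call $s$ the \emph{stage} of its sites.
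\end{construction}

Different stages are automatically transverse. This is the counterpart of the last step of the genericity proof in \cite[Section 3]{BHN}, where stability supplies transversality normal to a stratum.

\begin{lemma}\label{lem:orthogonal}
Let $y\in V_b\cap V_c$, where $b\neq c$ are sites of the same stage. If $a$ is a site of a later stage and $0<|x_ay|\leq2R_a$, then
\[
\langle\psi_b-\psi_c,\,d_a\rangle_y=O(\delta).
\]
\end{lemma}

\begin{proof}
Put $l=|x_ay|$. By construction, $x_a\in V_b\cap V_c$ and $l\leq2\delta\min\{R_b,R_c\}$. Lemmas \ref{lem:pair} and \ref{lem:conical} give
\[
\langle\psi_b,d_a\rangle_y=\frac{d_b(y)^2+l^2-d_b(x_a)^2}{2R_bl}+O(\delta)=\frac{\psi_b(y)-\psi_b(x_a)}l+O(\delta),
\]
and likewise for $c$. Subtract, and use that $\psi_b=\psi_c$ at both $y$ and $x_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stabilization}]
The case $n=0$ is trivial. For $n\geq1$, take the covers $\cV^1,\dots,\cV^{n+1}$ of Construction \ref{con:covers}. Below, \emph{regular} means $K$-regular for a constant $K$ that depends only on $n$ and $\eta(n)$. We fix $\delta$ small enough for Proposition \ref{prop:generic}, for Proposition \ref{prop:regular} with this $K$, and for the estimates that follow.

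\medskip
\noindent\textbf{Step 1}

Let $y\in X$ and $0\leq s\leq n+1$. For each stage $i\leq s$, choose a cell $V_{b_i}\in\cV^i$ containing $y$. Let $f^{y,s}$ be the map whose components are the differences $\psi_b-\psi_{b_i}$, where $i\leq s$ and $V_b$ runs through the other cells of $\cV^i$ containing $y$. It may have no components.

This map involves at most $(n+1)^2$ distance functions. They are strained at $y$, and the partial derivatives are at most $2$ in absolute value. Group the components by stage. By Lemma \ref{lem:pair} and Proposition \ref{prop:generic}, the diagonal blocks of the matrix of pairings are bounded below by $\eta-O(\delta)$. By Lemma \ref{lem:orthogonal}, the other blocks are $O(\delta)$. So $f^{y,s}$ is regular at $y$.

If $y$ lay on all $n+1$ walls, then $f^{y,n+1}$ would have at least $n+1$ components. Proposition \ref{prop:regular} excludes this, which proves assertion (2) of the theorem.

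Note also that near $y$, every cell of stage at most $s$ is either empty or the preimage under $f^{y,s}$ of a closed polyhedral cone.

\medskip
\noindent\textbf{Step 2}

Fix a cell $V_a\in\cV^s$. We construct a radial function on it. Let $S$ be the finite set of other sites of stage $s$ whose cells meet $V_a$. For $b\in S$, put $g_b=\psi_b-\psi_a$. This function is nonnegative on $V_a$, and vanishes there exactly on $V_a\cap V_b$.

By compactness of $V_a$, there is $\tau>0$ such that for every $y\in V_a$,
\begin{itemize}
\item the set $S(y)=\{b\in S\mid g_b(y)\leq\tau\}$ has at most $n$ elements;
\item the strict inequalities \eqref{eq:pair} hold at $y$ for $a$ and each $b\in S(y)$.
\end{itemize}
Choose a smooth nondecreasing function $\chi:\R\to\R$ that equals $t$ for $t\leq\tau/2$ and is constant for $t\geq\tau$. Define
\[
u=\frac1{d_a}\prod_{b\in S}\chi(g_b):V_a\setminus\{x_a\}\longrightarrow[0,\infty).
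\]
Then $u$ is proper and $u^{-1}(0)=\p V_a$. Near a point $y$, the factors with $b\notin S(y)$ are constant.

\medskip
\noindent\textbf{Step 3}

Mark $V_a\setminus\{x_a\}$ by $\cC_{s-1}$.

\begin{claim}
The function $u$ is a submersion with tame fibers of height at most $n-1$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $y\in V_a\setminus\{x_a\}$. Write $f=f^{y,s-1}$, with target $\R^k$.

Suppose first that $y\notin\p V_a$, so that $V_a$ is a neighborhood of $y$. Put $m_b=(\chi'/\chi)(g_b(y))\geq0$ for $b\in S(y)$, and
\[
m=\frac1{d_a(y)}+\sum_{b\in S(y)}m_b,\qquad U=\frac1m\log u .
\]
To first order at $y$, the function $U$ is a convex combination of $-d_a$ and the $g_b$ with $b\in S(y)$. In particular, its partial derivatives are at most $2$ in absolute value. For $b\in S(y)$, Lemma \ref{lem:pair} gives
\[
\langle g_b,d_a\rangle_y=\frac{R_a}{d_a(y)}\bigl(c_{ab}(y)-c_{aa}(y)\bigr)+O(\delta)\leq-\frac14 .
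\]
Hence $\langle U,d_a\rangle_y\leq-1/4$. The Cauchy-Schwarz inequality for the vectors of Lemma \ref{lem:strained} gives $\langle U,U\rangle_y\geq1/16-O(\delta)$. Lemma \ref{lem:orthogonal}, applied to $a$ and to each $b\in S(y)$, gives $\langle f_i,U\rangle_y=O(\delta)$.

Thus $(f,U)$ is regular at $y$. By Proposition \ref{prop:regular}, it is locally the projection of $F_0\times\R^k\times\R$ onto the last two factors, where $F_0$ is tame and carries the marking by $\cE$. The earlier cells correspond to polyhedral cones in $\R^k$. So $u$ is a submersion at $y$ for the marking by $\cC_{s-1}$, and its fiber is locally a product of tame spaces.

Now suppose that $y\in\p V_a$, and let $J=\{b\in S\mid g_b(y)=0\}$. Near $y$ we have
\[
V_a=\{g_b\geq0\text{ for all }b\in J\},\qquad u=\Theta\prod_{b\in J}g_b ,
\]
where $\Theta$ is a positive smooth function of $d_a$ and the $d_b$ with $b\in S(y)$. By Step 1, the map $(f,(g_b)_{b\in J})$ is regular at $y$. Multiply one of the $g_b$, $b\in J$, by $\Theta/\Theta(y)$, and call the resulting tuple $g'$. Since $g_b(y)=0$, the first derivatives at $y$ are unchanged, and at most $n$ further strained distance functions are involved. So $(f,g')$ is regular at $y$.

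In a product chart for $(f,g')$, the cell $V_a$ becomes $F_0\times\R^k\times[0,\infty)^J$. The function $u$ becomes a positive constant times the product of the coordinates in $[0,\infty)^J$. The map
\[
w\longmapsto\Bigl(w-(\min_bw_b)(1,\dots,1),\ \prod_bw_b\Bigr)
\]
is a homeomorphism from this orthant onto the product of its boundary with $[0,\infty)$, and the boundary is homeomorphic to $\R^{|J|-1}$. So $u$ is again a submersion at $y$, with a fiber that is locally a product of tame spaces. In both cases the heights add up to at most $n-1$.
\end{proof}

Lemma \ref{lem:isotopy} now gives a homeomorphism of marked spaces
\[
h_a:\p V_a\times[0,\infty)\longrightarrow V_a\setminus\{x_a\}
\]
over $[0,\infty)$. After composing with a marked homeomorphism of the first factor, we have $h_a(y,0)=y$. Thus $\cV^s$ is stable relative to $\cC_{s-1}$, which is assertion (1).
\end{proof}

\section{Examples}\label{sec:examples}

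The first example follows the construction in a case where the conclusion is classical.

\begin{example}[Convex surfaces]
Let $X$ be a closed convex surface in $\R^3$. The wall $X_1$ of the first cover is a finite graph, possibly with circle components. The second cover has a center at each branch point of this graph and further centers along its edges. Its wall cuts the graph in a finite set $X_2$. The third cover has a center at each point of $X_2$, so $X_3$ is empty.

Read backwards, the construction starts from the points of $X_2$. Coning them to the centers of the second stage subdivides the graph, and coning the graph to the centers of the first stage produces the triangles. The metric singularities of $X$ may be dense \cite{OS}, so the metric singular set cannot in general be made a subcomplex.
\end{example}

The second example shows that Theorem \ref{thm:main} cannot be improved to give a PL structure on Alexandrov spaces that are manifolds. The space is a well-known one, going back to Siebenmann \cite{Sie70}.

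\begin{example}[The $E_8$ orbifold]
The $E_8$ plumbing is a smooth $4$-manifold bounded by the Poincar\'e sphere $S^3/I^*$. Attaching the cone $D^4/I^*$ gives a closed smooth orbifold $O$. Any Riemannian orbifold metric makes $O$ an Alexandrov space. It is homotopy equivalent to Freedman's $E_8$-manifold, which has no Alexandrov metric by Corollary \ref{cor:manifolds}.

By the double suspension theorem of Edwards and Cannon \cite{Can}, the Alexandrov space $O\times S^1$ is a closed topological $5$-manifold. It is triangulable, but it has no PL manifold structure. If it had one, a regular fiber of a PL map homotopic to the projection onto $S^1$ would be a closed spin PL $4$-manifold of signature $\pm8$. This would contradict Rokhlin's theorem. So the first assertion of Corollary \ref{cor:manifolds} does not extend to dimension $5$.
\end{example}

\end{document}
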